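\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\D}{\operatorname{D}}
\newcommand{\hh}{\operatorname{H}}
\newcommand{\Der}{\operatorname{Der}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\cotan}{\operatorname{L}}
\newcommand{\susp}{\mathsf{\Sigma}}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fq}{\mathfrak q}
\newcommand{\vf}{\varphi}
\newcommand{\dd}{\mathsf d}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{theorema}{Theorem}
\renewcommand{\thetheorema}{\Alph{theorema}}
\theoremstyle{definition}
\newtheorem{chunk}[subsection]{}
\numberwithin{equation}{subsection}

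\begin{document}

\title[Eventual rigidity]{Eventual rigidity of the cotangent complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\vf\colon R\to S$ be a local homomorphism of commutative noetherian local rings, and suppose the residue field $k$ of $S$ has characteristic zero. We prove that the Andr\'e-Quillen homology $\D_n(S/R;k)$ is either zero for all large $n$ or nonzero for all large $n$. No hypothesis is imposed on $\vf$. In characteristic zero and in large degrees, this removes the assumption of finite flat dimension from the rigidity theorems of Avramov and Halperin, of Avramov, and of Briggs and Iyengar. The proof turns gaps in the cotangent complex into ideals in the homotopy Lie algebra of $R$, and uses these ideals to contract a dual de Rham complex.
\end{abstract}

\maketitle

\section*{Introduction}

This paper is about the set of degrees in which the cotangent complex $\cotan(\vf)$ of a map $\vf\colon R\to S$ of commutative noetherian rings has Andr\'e-Quillen homology. Briggs and Iyengar~\cite{BI} proved that if $\vf$ is locally of finite flat dimension and $\D_n(S/R;-)=0$ for one integer $n\ge1$, then $\vf$ is locally complete intersection, so these functors vanish in all higher degrees. We show that in characteristic zero rigidity persists, in large degrees, for every map.

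\begin{theorema}
\label{thmA}
Let $\vf\colon R\to S$ be a local homomorphism of noetherian local rings, where the residue field $k$ of $S$ has characteristic zero. If $\D_n(S/R;k)=0$ for infinitely many $n$, then $\D_n(S/R;k)=0$ for all $n\gg0$.
\end{theorema}

For maps of finite flat dimension this is due to Avramov and Halperin~\cite{AH}. It was extended to all degrees by Halperin~\cite{Ha} and Avramov~\cite{Av99}, and then to all characteristics in~\cite{BI}. In infinite flat dimension, rigidity has been known for special classes of maps. Avramov and Iyengar~\cite{AI} treat algebra retracts and maps of finite weak category, and Soto Levins and Watson~\cite{SW} treat maps of finite upper complete intersection dimension. We know of no earlier rigidity theorem for arbitrary maps.

In this generality one cannot conclude that $\vf$ is complete intersection, as the map $k[x]/(x^2)\to k$ shows. What one gets is finiteness of the cotangent complex.

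\begin{theorema}
\label{thmB}
Let $\vf\colon R\to S$ be a map of noetherian $\mathbb Q$-algebras, essentially of finite type. If $\D_n(S/R;-)=0$ for infinitely many $n$, then $\cotan(\vf)_\fq$ is a perfect complex for each prime ideal $\fq$ of $S$.

When $S$ is local there is an integer $N$ such that $\D_n(S/R;-)=0$ for a single $n\ge N$ implies $\D_i(S/R;-)=0$ for all $i\ge N$.
\end{theorema}

Finiteness of the cotangent complex is the hypothesis of Quillen's conjecture \cite[5.6]{Qu}, which predicts vanishing in all degrees $n\ge3$. Sch\"urg~\cite{Sc} has proved that conjecture in positive residue characteristic. Our results neither use nor imply it.

Theorem~\ref{thmA} does not contain the theorem of~\cite{BI}. It concerns only large degrees, and the proof gives no bound for $N$. It is also confined to residue characteristic zero. The natural general statement is Theorem~\ref{thmA} with no condition on $k$, and we have not been able to prove it; see~\ref{ch:limits}.

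Here is the difficulty in infinite flat dimension. For surjective $\vf$, the space $\D^*(S/R;k)$ is built from the kernel and the cokernel of the map of homotopy Lie algebras $\pi(S)\to\pi(R)$. The kernel is an ideal of $\pi(S)$. It can be handled by the method of \cite{AH,Br,BI}, in which perfect pieces of the cotangent complex produce radical elements. When the flat dimension is finite the cokernel is finite dimensional, but in general it is a large quotient of a Lie algebra by a subalgebra, and that method does not apply to it.

Two new steps deal with the cokernel. In Section~\ref{se:ideals} we use infinitely many gaps to lift a tail of $\cotan(\vf)$ to a complex over $R/\fm^N$, for arbitrarily large $N$. This shows that, up to a finite dimensional space, the image of $\pi(S)$ is an ideal of $\pi(R)$. In Section~\ref{se:local} we show that the derivations supplied by the gaps then commute on homology. An infinite family of them contracts the dual of a de Rham complex, and this contradicts a nonvanishing result proved in Section~\ref{se:duals}.

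The use of gaps to construct derivations goes back to Gulliksen~\cite{Gu} and Halperin~\cite{Ha}. The final contradiction is modelled on the depth argument of F\'elix, Halperin, Jacobsson, L\"ofwall, and Thomas~\cite{FHJLT}.

\section{Models and derivations}
\label{se:models}

This section sets up the differential graded (dg) tools; the basic reference is~\cite{Av98}. Until Section~\ref{se:general} we fix a field $k$ of characteristic zero, a power series ring $Q$ over $k$ in finitely many variables, and surjective local homomorphisms $Q\to R\to S$. The maximal ideal of $R$ is denoted $\fm$.

\begin{chunk}
\label{ch:models}
Our dg algebras are non-negatively graded and graded-commutative. Elements and maps are homogeneous, upper and lower degrees are related by $M^i=M_{-i}$, and $[-,-]$ is the graded commutator. Commutation is always meant in the graded sense. A \emph{chain derivation} is a derivation that commutes with the differential $\partial$.

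We write $C[V]$ for a semi-free extension of $C$ on a set of variables $V$, finite in each degree. A dg algebra $C$ is \emph{local} if $C=Q[V]$, where $V$ lies in positive degrees and $\partial V_1\subseteq\fm_Q$. It then has an augmentation $\epsilon\colon C\to k$, with kernel $\fm_C$. An extension $C\subseteq C[V]$ of local dg algebras is \emph{minimal} if
\[
\partial V\subseteq \fm_C\,C[V]+(V)^2\,.
\]
By killing minimal generators of homology, as in \cite[\S7.2]{Av98}, one constructs minimal extensions
\[
Q\subseteq A=Q[X]\subseteq B=A[Y]\subseteq K=B[T]
\]
with compatible quasi-isomorphisms $A\to R$, $B\to S$, and $K\to k$. We fix these. In the same way, each local dg algebra has a minimal extension that resolves $k$.
\end{chunk}

\begin{chunk}
\label{ch:aq}
For an extension $C\subseteq C'=C[V]$, the module of differentials $\Omega_{C'/C}$ is a semi-free dg $C'$-module with basis indexed by $V$. In the local case set
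\[
\D^*(C'/C)=\hh(\Der_C(C',k))=\Ext_{C'}(\Omega_{C'/C},k)\,.
\]
If the extension is minimal, then $\D^n(C'/C)$ is the dual of $kV_n$. In characteristic zero the complex $S\otimes_B\Omega_{B/A}$ represents the cotangent complex of $R\to S$, by \cite[9.5]{Qu}. Hence
\begin{equation}
\label{eq:rank}
\operatorname{rank}_k\D_n(S/R;k)=\operatorname{card}Y_n\,.
\end{equation}
\end{chunk}

\begin{chunk}
\label{ch:lie}
Let $C$ be one of $Q$, $A$, $B$, or $A[Y_{<n}]$, and set
\[
\pi(C)=\hh(\Der_C(K,K))\,.
\]
This is a graded Lie algebra. For $C=A$ and $C=B$ it is the homotopy Lie algebra of $R$ and of $S$, respectively; see \cite[\S10.2]{Av98}. The augmentation induces an isomorphism $\pi(C)\cong\D^*(K/C)$, so $\pi(C)$ lies in positive upper degrees. Since $Q$ is regular, $\pi(Q)=\pi^1(Q)$.

For a semi-free dg $C$-module $M$, composition makes $\Ext_C(M,k)=\hh(\Hom_C(M,K))$ a $\pi(C)$-module. This is the Yoneda action, taken through the natural map $\pi(C)\to\Ext_C(k,k)$.

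Let $C\subseteq C'$ be two of these algebras. Restriction gives an exact sequence
\[
0\to\Der_{C'}(K,K)\to\Der_C(K,K)\to\Der_C(C',K)\to0\,.
\]
The last complex is quasi-isomorphic to $\Der_C(C',k)$, so one gets the Jacobi-Zariski sequence
\begin{equation}
\label{eq:jz}
\cdots\to\pi^i(C')\to\pi^i(C)\xrightarrow{\ \rho\ }\D^i(C'/C)\xrightarrow{\ \eth\ }\pi^{i+1}(C')\to\cdots\,.
\end{equation}
If $v\in\Der_{C'}(K,K)$ and $w\in\Der_C(K,K)$, then $[v,w]$ and $vw$ agree on $C'$. Thus, up to sign, $\eth$ takes the Yoneda action of $\pi(C')$ to its adjoint action. In particular, \emph{$\eth$ maps $\pi(C')$-submodules onto ideals}. This is a characteristic zero counterpart of the equivariance theorem in~\cite{BI}.

From now on $\rho$, without a subscript, is the map $\pi(A)\to\D^*(B/A)$.
\end{chunk}

Let $k[V]$ be a free graded-commutative algebra on variables of positive degree. We call a set $\mathcal V$ of derivations of $k[V]$ \emph{transitive} if the maps $\epsilon v$, for $v\in\mathcal V$, span the graded dual of $kV$.

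\begin{lemma}
\label{le:transitive}
Let $\mathcal V$ be transitive and let $f\in k[V]$. If $\epsilon(v_1\cdots v_rf)=0$ for all $r\ge0$ and all $v_1,\dots,v_r\in\mathcal V$, then $f=0$.
\end{lemma}

\begin{proof}
Suppose $f$ lies in $(V)^r\setminus(V)^{r+1}$, with $r\ge1$. Since $k$ has characteristic zero, some partial derivative of the initial form of $f$ is nonzero. Hence $vf$ lies in $(V)^{r-1}\setminus(V)^r$ for some $v\in\mathcal V$. After $r$ such steps one reaches an element with nonzero constant term.
\end{proof}

\begin{chunk}
\label{ch:closure}
Let $C$ be local and let $K_C=C[V]$ be a minimal extension resolving $k$. The map $\Der_C(K_C,K_C)\to\Der_C(K_C,k)$ is a surjective quasi-isomorphism onto a complex with zero differential. Therefore the $C$-linear chain derivations of $K_C$ of negative degree induce a transitive set of derivations of $k\otimes_CK_C=k[V]$.

These derivations take boundaries to boundaries, and $\epsilon$ kills boundaries. By Lemma~\ref{le:transitive}, the differential of $k\otimes_CK_C$ is zero. For rings this is a theorem of Gulliksen and Schoeller; see \cite[\S6.3]{Av98}.
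\end{chunk}

\begin{chunk}
\label{ch:derham}
Let $C$ be $A$ or $A[Y_{<n}]$, and write $B=C[V]$. The \emph{de Rham algebra} of $B$ over $C$ is
\[
W=B[dV]\,,\qquad\text{where } |dy|=|y|-1 \text{ for } y\in V\,.
\]
Let $d$ be the $C$-linear derivation of $W$ sending $y$ to $dy$ and $dy$ to $0$. Extend $\partial$ to the derivation of $W$ with $[\partial,d]=0$. Let $W^a$ be the $B$-span of the monomials of length $a$ in $dV$. With the differential $\partial$ one has
\[
W^1\cong\susp^{-1}\Omega_{B/C}\quad\text{and}\quad W^a=\operatorname{Sym}^a_B(W^1)\,.
\]
The derivation $\Delta=\partial+d$ has square zero. Since $\Delta y=dy+\partial y$ and $\partial y\in B$, one has $W=C[V,\Delta V]$. As $k$ has characteristic zero, the inclusion $C\to(W,\Delta)$ is therefore a quasi-isomorphism. It has a retraction $\sigma\colon(W,\Delta)\to C$, sending $V$ and $\Delta V$ to zero.
\end{chunk}

\section{Gaps}
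\label{se:gaps}

An integer $m\ge1$ is a \emph{gap} if $Y_m=\emptyset$. By \eqref{eq:rank} this means $\D_m(S/R;k)=0$. In this section we record the splittings that gaps produce, and deal with the kernel of $\pi(S)\to\pi(R)$.

\begin{lemma}
\label{le:split}
Let $M$ be a dg $B$-module whose underlying graded module has a basis $E$ in non-negative degrees, with $E_m=\emptyset$. Then $M'=BE_{<m}$ is a dg submodule, and there are elements $e'\in e+M'$, for $e\in E_{>m}$, that span a dg submodule $M''$. In particular $M=M'\oplus M''$.
\end{lemma}

\begin{proof}
The differential of a basis element involves only basis elements of lower degree, so $M'$ is a semi-free dg submodule. It is quasi-isomorphic to $S\otimes_BM'$, so $\hh_i(M')=0$ for $i\ge m$.

We extend the identity of $M'$ to a morphism $p\colon M\to M'$, by induction on the degree of $e\in E_{>m}$. The element $p(\partial e)$ is a cycle of degree at least $m$, hence a boundary, and we choose $p(e)$ with $\partial p(e)=p(\partial e)$. The elements $e'=e-p(e)$ span the kernel of $p$.
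\end{proof}

\begin{chunk}
\label{ch:blocks}
Suppose there are infinitely many gaps, and let $C$ be $A$ or $A[Y_{<n}]$. Applying Lemma~\ref{le:split} at successive gaps gives a decomposition of dg $B$-modules
\begin{equation}
\label{eq:blocks}
\Omega_{B/C}=\bigoplus_jM_j\,,
\end{equation}
where each $M_j$ has a finite basis, and the degrees of these bases tend to infinity.

Let $m$ be a gap and let $y\in Y_{m-1}$ be a variable not in $C$. Lemma~\ref{le:split} gives a projection of $\Omega_{B/C}$ onto the submodule spanned by the basis elements of degree less than $m$. On that submodule the coefficient of the basis element indexed by $y$ is a chain map to $B$, because this element has maximal degree. The composite corresponds to a $C$-linear chain derivation
\[
\theta\colon B\to B\quad\text{of degree $-(m-1)$, with } \theta(y)=1\,.
\]
\end{chunk}

We use the following theorem from~\cite{FHJLT}: \emph{the sum of the solvable ideals in the homotopy Lie algebra of a noetherian local ring is finite dimensional.}

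\begin{proposition}
\label{pr:kernel}
If there are infinitely many gaps, then $\rho\colon\pi^i(A)\to\D^i(B/A)$ is surjective for $i\gg0$.
\end{proposition}

\begin{proof}
By \eqref{eq:blocks}, the $\pi(B)$-module $\D^*(B/A)$ is the direct sum of the finite dimensional submodules $\Ext_B(M_j,k)$. Their images under $\eth$ are finite dimensional ideals of $\pi(B)$, by~\ref{ch:lie}. Such ideals are nilpotent, since they lie in positive upper degrees. Thus the image of $\eth$ is finite dimensional, and \eqref{eq:jz} gives the result.
\end{proof}

\section{Ideals in the homotopy Lie algebra}
\label{se:ideals}

Throughout this section we assume that there are infinitely many gaps. For a gap $m$, set
\[
\fa_m=\bigoplus_{2\le i<m}\pi^i(A)\ \oplus\ \bigoplus_{i\ge m}\operatorname{Ker}\big(\rho\colon\pi^i(A)\to\D^i(B/A)\big)\,.
\]
In degrees at least $m$ this is the image of $\pi(B)$. Our aim is the following result.

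\begin{theorem}
\label{th:ideal}
For every sufficiently large gap $m$, the subspace $\fa_m$ is an ideal of $\pi(A)$.
\end{theorem}

The proof rests on a change of variables in the de Rham algebra.

\begin{chunk}
\label{ch:variables}
In this section $W$ is the de Rham algebra of $B$ over $A$, with the differential $\Delta$. The ideal $J=(dY)$ is a dg ideal, and $W/J=B$ as dg algebras. Let $\fn$ be the kernel of $W\to B\to k$.

A \emph{system of variables} is a family $Z=\{z_y\}_{y\in Y}$ of elements of $J$ such that
\[
|z_y|=|y|-1\,,\qquad z_y\equiv dy \pmod{\fn^2}\,,\qquad W=B[Z]\text{ as graded algebras.}
\]
Then $J=(Z)$, and $Z_{m-1}=\emptyset$ for each gap $m$. Minimality of $A\subseteq B$ gives $\Delta(dy)=-d\partial y\in\fn^2$. Since $\fn^2$ is a dg ideal, $\Delta Z\subseteq\fn^2$.
\end{chunk}

\begin{lemma}
\label{le:clear}
For each $N\ge1$ there are a system of variables $Z$ and a dg ideal $\fb\subseteq J$, generated by monomials in $Z$, such that:
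\begin{enumerate}
\item $\fb$ contains all but finitely many elements of $Z$;
\item each monomial in $Z$ of degree zero that lies in $\fb$ has length at least $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $N=1$ take $Z=dY$ and $\fb=J$. Suppose $Z$ and $\fb$ have been found for $N$.

The quotient $\fb/J\fb$ is a dg module over $W/J=B$. As a graded module it is free on the minimal monomial generators of $\fb$. A minimal generator that is not a variable involves only the finitely many variables outside $\fb$, so there are finitely many such generators. Choose a gap $m$ such that $m-1$ exceeds their degrees and the degrees of the variables outside $\fb$.

The basis of $\fb/J\fb$ has no element of degree $m-1$, and in higher degrees it is $Z_{\ge m}$. By Lemma~\ref{le:split}, each $z\in Z_{\ge m}$ can be replaced by an element
\[
z'=z+\sum_\mu b_\mu\mu\qquad\text{so that}\qquad \Delta z'\in(Z'_{\ge m})+J\fb\,.
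\]
Here $\mu$ runs over the minimal generators of $\fb$ of degree less than $m-1$, and $b_\mu\in B$. Put $z'=z$ for the variables of lower degree.

The monomials $\mu$ involve only unchanged variables, and each $b_\mu$ has positive degree. Hence $Z'$ is a system of variables. Moreover $\fb$ is generated by $Z'_{\ge m}$ and the monomials $\mu$. Therefore
\[
\fb'=(Z'_{\ge m})+J\fb
\]
is a dg ideal generated by monomials in $Z'$, and it satisfies (1). A monomial of degree zero in $\fb'$ lies in $J\fb$, so it has length at least $N+1$.
\end{proof}

We also need a theorem of Levin~\cite{Le75}, see also~\cite{Av78}: \emph{for $N\gg0$ the natural map $\Ext_{R/\fm^N}(k,k)\to\Ext_R(k,k)$ is surjective.}

\begin{proof}[Proof of Theorem~\ref{th:ideal}]
Fix $N$ as in Levin's theorem, set $\bar R=R/\fm^N$, and take $Z$ and $\fb$ from Lemma~\ref{le:clear}. Consider the morphism of dg algebras
\[
\psi\colon W\xrightarrow{\ \sigma\ }A\to\bar R\,.
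\]
It kills elements of positive degree. It sends $J$ into $\fm\bar R$, since $\sigma(dy)=-\partial y\in\fm_Q$ for $y\in Y_1$. Condition (2) therefore gives $\psi(\fb)=0$.

Let $\delta\colon W\to\bar R\otimes_W\Omega_{W/Q}$ be induced by the universal derivation. Its target is a complex of free $\bar R$-modules with basis $\delta X\cup\delta Y\cup\delta Z$. For $w\in W$ and a monomial $\mu\in\fb$ one has $\delta(w\mu)=\psi(w)\delta\mu$. Hence
\[
\delta(\fb)\subseteq\bar R\,\delta Z\,.
\]
Let $m\ge2$ be any gap with $Z_{\ge m}\subseteq\fb$. For $z\in Z_{\ge m}$, the differential of $\delta z$ is $\delta(\Delta z)$, which lies in $\bar R\,\delta Z_{|z|-1}$. As $Z_{m-1}=\emptyset$, the module
\[
G=\bar R\,\delta Z_{\ge m}
\]
is a subcomplex. Since $\Delta Z\subseteq\fn^2$, the complex $k\otimes_{\bar R}G$ has zero differential.

The retraction $\sigma$ induces a morphism $G\to\bar R\otimes_A\Omega_{A/Q}$, and hence a map
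\[
g\colon\D^*(A/Q)\cong\Ext_{\bar R}(\bar R\otimes_A\Omega_{A/Q},k)\longrightarrow\Ext_{\bar R}(G,k)=\Hom_{\bar R}(G,k)
\]
that is linear over $\Ext_{\bar R}(k,k)$. This algebra acts on the source through its surjection onto $\Ext_R(k,k)=\Ext_A(k,k)$. Thus $\operatorname{Ker}g$ is a $\pi(A)$-submodule.

Let $\eth\colon\D^{i-1}(A/Q)\to\pi^i(A)$ be the connecting map for $Q\subseteq A$. It is surjective for $i\ge2$, because $\pi(Q)=\pi^1(Q)$. Let $\eta\colon A\to k$ be a chain derivation representing a class in its source. The restriction of $\eta\sigma$ to $B$ is the extension of $\eta$ that vanishes on $Y$. By the construction of connecting maps, $\rho\eth(\eta)(y)=\pm\eta\sigma(\partial y)$ for $y\in Y$. Since $\eta\sigma$ kills $\fn^2$ and $\Delta Y$, for $y\in Y_{>m}$ one gets
\[
g(\eta)(\delta z_y)=\eta\sigma(dy)=-\eta\sigma(\partial y)=\pm\rho\eth(\eta)(y)\,.
\]
Hence $\fa_m=\eth(\operatorname{Ker}g)$, and this is an ideal by~\ref{ch:lie}.
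\end{proof}

\section{Matlis duals}
\label{se:duals}

For a dg module $M$ we write $M^\vee$ for the graded module of $Q$-linear maps from $M$ to the injective hull of $k$ over $Q$. The result below makes no assumption on gaps. It is a relative, for chain algebras, of results on fibrations in~\cite{FHT}.

\begin{proposition}
\label{pr:nonzero}
For each $n$, the dg algebra $C=A[Y_{<n}]$ satisfies $\Tor^C(k,C^\vee)\ne0$.
\end{proposition}

\begin{proof}
One has $\Tor^A(k,A^\vee)\cong\Tor^R(k,R^\vee)\cong\Ext_R(k,R)^\vee\ne0$. It thus suffices to prove, for an extension $C\subseteq C'=C[y]$ of local dg algebras, that
\[
\Tor^{C'}(k,C'^\vee)=0\quad\text{implies}\quad\Tor^C(k,C^\vee)=0\,.
\]

Suppose $|y|$ is odd. The coefficient of $y$ is a cycle that freely generates the dg $C'$-module $\Hom_C(C',C)$. Hence $C'^\vee=\Hom_C(C',C^\vee)$ is a shift of $C'\otimes_CC^\vee$, and the two Tor modules agree up to a shift.

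Suppose $|y|$ is even. Let $K_C$ be a minimal extension of $C$ resolving $k$, and set
\[
H=\hh(K_C\otimes_CC'^\vee)=\Tor^C(k,C'^\vee)\,.
\]
There is an exact sequence of dg $C$-modules
\[
0\to C\to C'\xrightarrow{\ \partial/\partial y\ }\susp^{|y|}C'\to0\,,
\]
so it suffices to show that $H=0$.

Choose $t\in K_C$ with $\partial t=\partial y$. Then $u=y-t$ is a cycle, and $K_C\otimes_CC'=K_C[u]$. Adjoining an exterior variable to kill $u$ gives a semi-free resolution of $k$ over $C'$. The vanishing of $\Tor^{C'}(k,C'^\vee)$ therefore says that multiplication by $u$ is bijective on $H$. There are two cases.

\emph{Case 1: some $C$-linear chain derivation $v$ of $K_C$ takes $t$ to a unit of $Q$.} Scale $v$ so that $v(t)=-1$. Then $v\otimes1$ acts on $H$ with $[v,u]=1$. The action is locally nilpotent, because $v$ lowers degrees in $K_C$. If $H\ne0$, choose a nonzero $x\in H$ with $vx=0$, and write $x=ux'$. For the largest $r$ with $v^rx'\ne0$ one gets
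\[
0=v^{r+1}(ux')=(r+1)v^rx'\,,
\]
which is impossible.

\emph{Case 2: there is no such derivation.} For each $C$-linear chain derivation $v$ of $K_C$ of negative degree, $v(t)$ is a cycle, since $\partial t\in C$. It is either a boundary or an element of $\fm_Q$. Hence $\epsilon(v_1\cdots v_rt)=0$ for all such derivations $v_1,\dots,v_r$. By \ref{ch:closure} and Lemma~\ref{le:transitive}, one has $t\in\fm_CK_C$, so $u\in\fm_{C'}(K_C\otimes_CC')$. Every element of $C'^\vee$ is annihilated by a power of $\fm_{C'}$. Thus $u$ is locally nilpotent on $H$. Being also bijective, it forces $H=0$.
\end{proof}

\section{Surjective maps}
\label{se:local}

In this section we prove Theorem~\ref{thmA} for the map $R\to S$, in the following form.

\begin{theorem}
\label{th:local}
If there are infinitely many gaps, then $Y$ is finite.
\end{theorem}

We begin with the criterion that will be used to contract a complex.

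\begin{lemma}
\label{le:acyclic}
Let $U=\bigoplus_{a\ge0}U_{(a)}$ be a direct sum of graded vector spaces; call $a$ the weight. Let $\dd$ be an operator of odd degree that lowers weight by one, with $\dd^2=0$. Fix $a\ge0$. For $0\le i\le a$, let $e_i$ be an operator raising weight by one and $f_i$ an operator preserving weight. Set $\lambda_i=[e_i,\dd]$, and suppose that
\[
[\lambda_i,e_j]=0\quad\text{and}\quad[\lambda_i,f_j]=\delta_{ij}\qquad\text{for all } i,j\,.
\]
Then every cycle $c\in U_{(a)}$ annihilated by $\lambda_0,\dots,\lambda_a$ is a boundary.
\end{lemma}

\begin{proof}
We induce on $a$. Each $\lambda_i$ commutes with $\dd$. The subspace $U'=\operatorname{Ker}\lambda_a$ is therefore a subcomplex, and it is stable under $e_i$ and $f_i$ for $i<a$.

Set $c_1=f_ac$. Then $\lambda_ac_1=c$, and $\lambda_ic_1=0$ for $i<a$. Hence $\dd c_1$ is a cycle of weight $a-1$ in $U'$, annihilated by $\lambda_0,\dots,\lambda_{a-1}$. By induction $\dd c_1=\dd c_2$ for some $c_2\in U'_{(a)}$; when $a=0$ take $c_2=0$. Now $c_1-c_2$ is a cycle, and so
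\[
c=\lambda_a(c_1-c_2)=\pm\dd e_a(c_1-c_2)\,.\qedhere
\]
\end{proof}

\begin{chunk}
\label{ch:setup}
For the rest of the section assume that there are infinitely many gaps and, for a contradiction, that $Y$ is infinite. Fix a gap $n\ge2$ such that $\rho$ is surjective in degrees greater than $n$, and $\fa_m$ is an ideal for all gaps $m\ge n$. This is possible by Proposition~\ref{pr:kernel} and Theorem~\ref{th:ideal}. Set
\[
C=A[Y_{<n}]\quad\text{and}\quad V=Y_{>n}\,,
\]
and let $W$ now be the de Rham algebra of $B$ over $C$. Unadorned tensor products are over $C$, and $W$ carries the differential $\partial$ unless we say otherwise.

The natural map $\D^*(B/C)\to\D^*(B/A)$ identifies its source with $\D^{>n}(B/A)$. By naturality of \eqref{eq:jz}, the map $\rho_C\colon\pi(C)\to\D^*(B/C)$ is the composite of $\pi(C)\to\pi(A)$ with $\rho$, and the connecting map $\D^*(B/C)\to\pi^{*+1}(B)$ is zero. Thus $\rho_C$ is surjective.

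That connecting map is dual to the linear part $kT\to kV$ of the differential of $K$. Hence $K=C[V,T]$ is a minimal extension of $C$. By \ref{ch:closure} the differential of $k\otimes K$ is zero, and then so are those of $k\otimes B$ and $k\otimes W$. Therefore
\[
F:=\hh(K\otimes B)=k[V]\quad\text{and}\quad\hh(K\otimes W)=k[V,dV]\,.
\]

Taking symmetric powers in \eqref{eq:blocks} writes each $W^a$ as a direct sum of dg $B$-modules with finite bases. We call these summands the \emph{blocks} of $W$. Only finitely many blocks are nonzero in each degree, so $W^\vee$ is the direct sum of their duals. Each block $P$ has bounded homology, as $B\simeq S$. Hence $\hh(K\otimes P^\vee)$ is bounded below.
\end{chunk}

\begin{lemma}
\label{le:ghost}
Let $h\colon P\to P'$ be a $B$-linear chain map, of any degree, between blocks. If $\hh(K\otimes h)=0$, then $\hh(K\otimes h^\vee)=0$.
\end{lemma}

\begin{proof}
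The complexes $k\otimes P$ and $k\otimes P'$ have zero differentials. The hypothesis thus gives $k\otimes h=0$, and so $k\otimes_Bh=0$.

View $K\otimes B$ as a semi-free dg $B$-module through its second factor. The $B$-linear map $K\otimes B\to K\otimes k$ is injective on homology, where it is the inclusion $k[V]\subseteq k[V,T]$. Its target is a complex of $k$-vector spaces, on which $B$ acts through $k$. Projecting onto the image of the homology shows that $K\otimes B$ is quasi-isomorphic to a direct sum of shifts of $k$.

It follows that $\hh(K\otimes P^\vee)$ is a direct sum of shifts of $\Tor^B(k,P^\vee)$, naturally in $P$. Since $P$ has a finite basis, $P^\vee\cong B^\vee\otimes_B\Hom_B(P,B)$. This gives a natural isomorphism
\[
\Tor^B(k,P^\vee)\cong\Tor^B(k,B^\vee)\otimes_k\Hom_B(P,k)\,.
\]
The map $h$ induces zero on the last factor.
\end{proof}

\begin{chunk}
\label{ch:cartan}
As $Y$ is infinite, there are gaps $n<m_1<m_2<\cdots$ and variables $y_i\in V$ of degree $m_i-1$. By \ref{ch:blocks} there are $C$-linear chain derivations $\theta_i$ of $B$ with $\theta_i(y_i)=1$. We write $\bar\theta_i$ for the induced derivations of $F$.

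Let $\iota_i$ be the derivation of $W$ that vanishes on $B$ and satisfies $\iota_i(db)=\theta_i(b)$ for $b\in B$. Set $L_i=[\iota_i,d]$. Both $\iota_i$ and $L_i$ commute with $\partial$. The derivation $L_i$ extends $\theta_i$, commutes with $d$, and preserves each $W^a$.

By the Leibniz rule, the components of $L_i$ between distinct blocks are $B$-linear. The derivation $[L_i,\iota_j]$ vanishes on $B$, so it is $B$-linear as well.
\end{chunk}

The next lemma is where Theorem~\ref{th:ideal} enters.

\begin{lemma}
\label{le:central}
For all $i,j\ge1$ the following statements hold.
\begin{enumerate}
\item $[\bar\theta_i,\bar\theta_j]=0$ on $F$.
\item $[L_i,\iota_j]$ induces zero on $\hh(K\otimes W)$.
\item Each component of $L_i$ between distinct blocks induces zero on $\hh(K\otimes-)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a chain derivation $v\in\Der_C(K,K)$ of negative degree, let $\hat v$ be the operator that $v\otimes1$ induces on $\hh(K\otimes-)$. It commutes with every map induced from the second factor. In particular, it preserves the summands of $\hh(K\otimes W)$ given by the blocks. All three statements therefore follow once we show that $L_i$ acts on $\hh(K\otimes W)$ as $\hat\chi$ for some $\chi$.

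We first claim that, as derivations from $F$ to $k$,
\begin{equation}
\label{eq:origin}
\epsilon\hat v=-\rho_C(v)\,.
\end{equation}
Indeed, multiplication $K\otimes B\to K$ takes a cycle $f$ of positive degree to a boundary. Applying $\epsilon v$ to that boundary gives zero. By the Leibniz rule it also gives $\epsilon\hat v(f)+\rho_C(v)(f)$, which proves the claim. As $\rho_C$ is surjective, the derivations $\hat v$ of $F$ form a transitive set.

Choose a chain derivation $\chi$ with $\rho_C(\chi)=-\epsilon\bar\theta_i$, and set $w=\bar\theta_i-\hat\chi$. Then $\epsilon w=0$. For $r\ge1$ one has
\[
[\hat v_1,[\dots,[\hat v_r,w]]]=-\hat\xi\,,\qquad\text{where }\xi=[v_1,[\dots,[v_r,\chi]]]\,.
\]
The class of $\chi$ in $\pi(A)$ has upper degree $m_i-1$, so it lies in the ideal $\fa_{m_i}$. The class of $\xi$ then lies in $\fa_{m_i}$ too, and has upper degree at least $m_i$. Hence $\rho_C(\xi)=0$, and $\epsilon\hat\xi=0$ by \eqref{eq:origin}.

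Moving $w$ to the left writes $\hat v_1\cdots\hat v_rw$ as a signed sum of composites whose leftmost factor is $w$ or one of these iterated brackets. Thus $\epsilon(\hat v_1\cdots\hat v_rwf)=0$ for all $f\in F$. Lemma~\ref{le:transitive} gives $w=0$.

So $L_i$ and $\hat\chi$ agree on $F$. Both act on $\hh(K\otimes W)=k[V,dV]$ as derivations commuting with $d$, so they agree on the whole algebra.
\end{proof}

\begin{chunk}
\label{ch:coordinates}
There are elements $f_j\in F$ with $\bar\theta_i(f_j)=\delta_{ij}$ for all $i,j\ge1$. To see this, suppose $f_1,\dots,f_{j-1}$ have been found. For $i<j$ define an operator of degree zero on $F$ by
\[
p_i=\sum_{r\ge0}\frac{(-1)^r}{r!}\,f_i^r\,\bar\theta_i^r\,.
\]
The sum is locally finite, because $\bar\theta_i$ lowers degrees. When $\bar\theta_i$ has odd degree the sum has only two terms, and $\bar\theta_i^2=0$ by Lemma~\ref{le:central}(1).

One has $p_i(1)=1$ and $\bar\theta_ip_i=0$. By the same lemma, $p_i$ commutes with $\bar\theta_l$ for $l\ne i$. Set $f_j=p_1\cdots p_{j-1}(y_j)$. Then $\bar\theta_j(f_j)=1$, and $\bar\theta_i(f_j)=0$ for $i<j$. For $i>j$ one has $\bar\theta_i(f_j)=0$ for degree reasons.
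\end{chunk}

\begin{proof}[Proof of Theorem~\ref{th:local}]
We work in the setting of~\ref{ch:setup}. An operator $h$ on $W$ acts on $W^\vee$ by $h^\vee(\phi)=-(-1)^{|h||\phi|}\phi h$, and this rule preserves commutators. Set
\[
U_{(a)}=\hh(K\otimes(W^a)^\vee)\quad\text{and}\quad U=\bigoplus_{a\ge0}U_{(a)}\,.
\]
Let $\dd$, $e_i$, and $\lambda_i$ be the operators on $U$ induced by $d^\vee$, $\iota_i^\vee$, and $L_i^\vee$. Then $\dd$ lowers weight by one, $e_i$ raises it by one, and $\lambda_i=[e_i,\dd]$.

Each $U_{(a)}$ is a module over $F=\hh(K\otimes B)$. The Leibniz rule and \ref{ch:coordinates} give
\[
[\lambda_i,f_j]=\bar\theta_i(f_j)=\delta_{ij}\,.
\]
The space $U$ is the direct sum of the spaces $\hh(K\otimes P^\vee)$, with $P$ ranging over the blocks. Lemma~\ref{le:central}(2), together with Lemma~\ref{le:ghost} applied to each component, gives
\[
[\lambda_i,e_j]=0\,.
\]
In the same way, Lemmas~\ref{le:central}(3) and~\ref{le:ghost} show that $\lambda_i$ preserves each summand $\hh(K\otimes P^\vee)$. These summands are bounded below, and $\lambda_i$ lowers degrees by $m_i-1$. Hence each element of $U$ is annihilated by $\lambda_i$ for all $i\gg0$.

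Given a cycle of weight $a$, apply Lemma~\ref{le:acyclic} with $a+1$ sufficiently large indices. It shows that the cycle is a boundary. Thus $(U,\dd)$ is acyclic.

Now give $W$ the differential $\Delta$, and filter $K\otimes W^\vee$ by the subcomplexes $\bigoplus_{a\le s}K\otimes(W^a)^\vee$, for $s\ge0$. The filtration is exhaustive and bounded below, so its spectral sequence converges. The first page is $(U,\dd)$, so $K\otimes W^\vee$ is acyclic. Since $C\to(W,\Delta)$ is a quasi-isomorphism, we get $\Tor^C(k,C^\vee)=0$. This contradicts Proposition~\ref{pr:nonzero}.
\end{proof}

\section{Arbitrary maps}
\label{se:general}

It remains to deduce the theorems in the Introduction. We also give a numerical consequence, and describe the limits of the method.

\begin{proof}[Proof of Theorem~\ref{thmA}]
The composite $R\to S\to\widehat S$ has a Cohen factorisation $R\to R'\to\widehat S$, in which $R'$ is a complete local ring and the second map is surjective. By \cite[Lemma~1.7]{Av99} one has
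\[
\D_n(S/R;k)\cong\D_n(\widehat S/R';k)\qquad\text{for } n\ge2\,.
\]
We may thus assume that $R$ is complete and $\vf$ is surjective. Since $k$ has characteristic zero, $R$ is a quotient of a power series ring over $k$. Now apply Theorem~\ref{th:local} and \eqref{eq:rank}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmB}]
The cotangent complex commutes with localisation, so we may assume that $\vf$ is local. As $\vf$ is essentially of finite type, $\cotan(\vf)$ has a minimal free resolution, whose $n$th module has the same rank as $\D_n(S/R;k)$. By Theorem~\ref{thmA}, either this resolution is bounded, or $\D_n(S/R;k)\ne0$ for all $n\gg0$.

The first assertion follows. For the second, in the bounded case take $N$ greater than the length of the resolution. In the other case take $N$ such that $\D_n(S/R;k)\ne0$ for all $n\ge N$; then no functor $\D_n(S/R;-)$ with $n\ge N$ vanishes.
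\end{proof}

The $n$th deviation $\varepsilon_n(R)$ of a local ring $R$ is the rank of $\pi^n(R)$. A surjective local map $R\to S$ is \emph{large}, in the sense of Levin~\cite{Le80}, if $\Ext_S(k,k)\to\Ext_R(k,k)$ is injective.

\begin{corollary}
\label{co:large}
Let $R\to S$ be a large homomorphism in residue characteristic zero. Then either $\varepsilon_n(R)=\varepsilon_n(S)$ for all $n\gg0$, or $\varepsilon_n(R)>\varepsilon_n(S)$ for all $n\gg0$.
\end{corollary}

\begin{proof}
We may complete both rings. The map $\pi(S)\to\pi(R)$ is injective, so \eqref{eq:jz} shows that $\D_n(S/R;k)$ has rank $\varepsilon_n(R)-\varepsilon_n(S)$. Apply Theorem~\ref{thmA}.
\end{proof}

For $S=k$ this says that the deviations of $R$ are eventually zero or eventually positive, as is known from \cite{AH,Ha}.

\begin{chunk}
\label{ch:limits}
Theorem~\ref{thmA} does not extend to dg algebras with bounded homology. The homotopy Lie algebra of the trivial extension $C=k\ltimes\susp^3k^2$ is free on two generators of degree four. So the Andr\'e-Quillen homology of $C\to k$ is nonzero exactly in the positive degrees divisible by four. The step that fails is Lemma~\ref{le:split}, which needs the homology of $B$ to be concentrated in degree zero.

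In positive residue characteristic, dg algebra models do not compute the cotangent complex, and the quasi-isomorphism in~\ref{ch:derham} is not available. We do not know whether Theorem~\ref{thmA} holds there. If it does, then by~\cite{Sc} every local homomorphism in that setting satisfies either $\D_n(S/R;k)=0$ for all $n\ge3$, or $\D_n(S/R;k)\ne0$ for all $n\gg0$.
\end{chunk}

\end{document}
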